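\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, hyperref, enumerate}
\usepackage[paper=a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\cd}{{\cc^2}}
\newcommand{\e}{\varepsilon}
\newcommand{\fr}{\partial}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\jstar}{J^*}
\DeclareMathOperator{\jac}{Jac}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{question}[prop]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\begin{document}

\title[Critical recurrence and the Palis dichotomy]{Critical recurrence and the Palis dichotomy for polynomial automorphisms of $\cd$}
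\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complex Hénon map without recurrent critical points is either hyperbolic or a limit of polynomial automorphisms with homoclinic tangencies near its Julia set. There is no restriction on the Jacobian, and all quasi-hyperbolic maps are covered. We also show that a Collet--Eckmann critical point, recurrent or not, forces bifurcations. In particular, stability under polynomial perturbations implies the transversality of Pesin stable and unstable manifolds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Bedford and Dujardin \cite{BD} asked whether the hyperbolicity of a complex Hénon map can be read from its topological dynamics. They showed that a dissipative map which is conjugate to a hyperbolic one near its Julia set is itself hyperbolic. Behind their question stands an older one, in which no hyperbolic model is given in advance.

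\begin{question}\label{q:main}
Must a complex Hénon map be hyperbolic if small perturbations do not change its dynamics? Is every non-hyperbolic one a limit of maps with homoclinic tangencies?
\end{question}

These are the complex forms of the stability conjecture and of the Palis density conjecture. We answer both positively when the critical points are non-recurrent and the perturbations are allowed to raise the degree.

A \emph{complex Hénon map} is a polynomial automorphism $f$ of $\cd$ of dynamical degree $d\geq 2$. Its Jacobian is a constant $b\neq 0$. We write $K^\pm$ for the sets of points with bounded forward or backward orbit, $G^\pm$ for their Green functions, $K=K^+\cap K^-$ and $J=\fr K^+\cap\fr K^-$. The closure $\jstar$ of the set of saddle periodic points is contained in $J$. The map is \emph{hyperbolic} if $J$ is a hyperbolic set \cite{BS1}. By a theorem of Dujardin \cite{D1}, this holds as soon as $\jstar$ is a hyperbolic set.

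\subsection{One-dimensional polynomials}
In one variable, the first part of Question \ref{q:main} is the Fatou conjecture. It is classical that a non-recurrent critical point in the Julia set causes bifurcations. Levin \cite{Le} and Avila \cite{Av} obtained the same conclusion under summability conditions, which include the Collet--Eckmann condition for polynomials. (A proof of the no invariant line fields conjecture, which implies the Fatou conjecture, has been announced by Ye, Chen and Zhao, as reported in \cite{LC}. Nothing below depends on it.)

Our starting point is that in a stable family the periodic points move with bounded speed, by the Cauchy estimates. At Jacobian zero this remark is already enough.

\begin{prop}\label{prop:degenerate}
Let $p$ be a polynomial of degree $d\geq 2$ with a critical point in its Julia set $J_p$. Then there are arbitrarily small $b\neq 0$ for which $(z,w)\mapsto (p(z)-bw,z)$ has a homoclinic tangency.
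\end{prop}

\begin{proof}
Suppose that there is no tangency for $0<\abs{b}<\beta<d^{-2}$. For Jacobians smaller than $d^{-2}$, tangencies are dense in the bifurcation locus \cite{DL}. Hence no periodic point changes type over this punctured disk. Every repelling cycle of $p$ therefore continues to a periodic solution of $x_{n+1}=p(x_n)-bx_{n-1}$ which is holomorphic in $\abs{b}<\beta$. These solutions are uniformly bounded, so their derivatives at $b=0$ satisfy
\[
w_{n+1}=p'(x_n)w_n-x_{n-1},\qquad \abs{w_n}\leq C,
\]
with $C$ independent of the cycle. Every two-sided orbit $(x_n)$ of $p$ in $J_p$ is a pointwise limit of repelling cycles, so it carries a solution $(w_n)$ with the same bound.

Take two such orbits which agree for $n\geq 0$, with $x_0$ a repelling periodic point. The difference $\Delta_n$ of the two solutions is bounded and satisfies $\Delta_{n+1}=p'(x_n)\Delta_n$ for $n\geq 1$. Thus $\Delta_1=0$. The equation for $n=0$ then shows that any two preimages of $x_0$ are within $2C\abs{p'(x_0)}$ of each other. Let $x_0$ tend to a critical point $c\in J_p$. We find that $c$ has a single preimage $z_1$, so $p=c+a(z-z_1)^d$. Then $c=z_1$ is a superattracting fixed point, which is absurd.
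\end{proof}

This argument needs two distinct pasts with the same future. It does not apply when $b\neq 0$.

\subsection{Real diffeomorphisms}
In the $C^1$ topology the stability conjecture is a theorem of Mañé \cite{M2}, and the Palis conjecture for surfaces is a theorem of Pujals and Sambarino \cite{PS}. Their proofs rely on perturbations with small support, which have no holomorphic counterpart. A polynomial perturbation acts at every point of an orbit, and the contributions of the different points may cancel. For instance, there are non-zero summable atomic measures in the disk which annihilate all polynomials (Wolff's example, see \cite{RS}). Our main task is to exclude such cancellations.

\subsection{Critical points}
Given $c\in K$ and a covector $\ell$ at $c$, put
\[
c_n=f^n(c),\qquad \ell_n=\ell\circ (Df^n_c)^{-1}\qquad (n\in\zz).
\]
If $\ell=\det(v,\cdot)$, then $\norm{\ell_n}=\abs{b}^{-n}\norm{Df^n_c(v)}$. The one-dimensional analogue of $\ell_n$ is the inverse of the derivative along the orbit of a critical value.

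\begin{defi}
A point $c\in\jstar$ is \emph{critical} if there is a covector $\ell\neq 0$ at $c$ such that $(\ell_n)_{n\in\zz}$ is bounded. A critical point is
\begin{enumerate}[(i)]
\item \emph{recurrent} if $c\in\alpha(c)\cup\omega(c)$;
\item \emph{Misiurewicz} if $\alpha(c)\cup\omega(c)$ contains no critical point;
\item \emph{Collet--Eckmann} if $\ell$ can be chosen with $\norm{\ell_n}\leq Ce^{-\gamma\abs{n}}$ for some $C,\gamma>0$.
\end{enumerate}
\end{defi}

This is a cotangent version of the notion behind Mañé's quasi-Anosov condition \cite{M1}. A map is hyperbolic if and only if it has no critical point (Proposition \ref{prop:criterion}). A homoclinic tangency is a Misiurewicz critical point, and a neutral periodic point in $\jstar$ is a recurrent one.

\subsection{Perturbations}
Fix a closed ball $B$ containing $K$ in its interior. A \emph{shear family} through $f$ is a family
\[
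f_t=\sigma_t\circ f,\qquad \sigma_t(z)=z+t\,\pi(z)^k\,e,
\]
where $e\in\cd$, $k\geq 0$, and $\pi$ is a linear form with $\pi(e)=0$. Each $f_t$ is a polynomial automorphism with Jacobian $b$, and $f_t\to f$ locally uniformly as $t\to 0$. Perturbations of higher degree were also used by Buzzard \cite{Bu} to obtain the complex Newhouse phenomenon.

For $k\geq 2$ the map $f_t$ may have new dynamics far away, which says nothing about $f$. We therefore only consider the set $K_t$ of points whose full $f_t$-orbit stays in $B$. By compactness, $K_t$ lies in the interior of $B$ for small $t$.

We call the family \emph{stable} if there is $\e>0$ such that, for every $n$, the number of fixed points of $f_t^n$ in $K_t$ is constant on $\dd_\e=\set{\abs{t}<\e}$. This holds in particular if the maps $f_t\vert_{K_t}$ are all topologically conjugate. We call $f$ \emph{stable} if every shear family through $f$ is stable, with no uniformity required of $\e$.

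If $f$ is hyperbolic, so is its chain recurrent set, which is upper semicontinuous under perturbation. Hyperbolic maps are therefore stable, and $K_t$ contains no homoclinic tangency for small $t$.

\subsection{Results and outline}

\begin{thm}\label{thm:main}
Let $f$ be a complex Hénon map without recurrent critical points. Then exactly one of the following holds.
\begin{enumerate}
\item $f$ is hyperbolic.
\item There are a shear family $(f_t)$ through $f$ which is not stable, and parameters $t_j\to 0$, such that $f_{t_j}$ has a homoclinic tangency in $K_{t_j}$.
\end{enumerate}
This applies in particular to every quasi-hyperbolic map.
\end{thm}

The next result allows recurrence, and concerns a single critical point.

\begin{thm}\label{thm:CE}
A stable complex Hénon map has no Collet--Eckmann critical point.
\end{thm}

It gives a non-uniform version of the strong transversality condition, with no hyperbolicity assumption on $f$ (Corollary \ref{cor:pesin}).

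The closest earlier results are the following. Dujardin and Lyubich \cite{DL} proved that for $\abs{b}<d^{-2}$, weakly stable maps and maps with homoclinic tangencies together form a dense set. This leaves open whether stable maps are hyperbolic. Weak stability preserves hyperbolicity \cite{BeD}. Lyubich and Peters \cite{LP} treated maps with $\abs{b}<d^{-2}$ and a dominated splitting, and Yampolsky and Yang \cite{YY} showed the instability of certain semi-Siegel maps. Tangencies between the invariant manifolds of \emph{periodic} points are not persistent in fixed degree, by Buzzard, Hruska and Ilyashenko \cite{BHI}. When they persist in a subfamily with a non-constant modulus, they cause bifurcations \cite{D2}. These last two results rely on periodicity. Here the critical orbit need not be asymptotic to a cycle, and the Jacobian is arbitrary and stays fixed.

We do not settle Question \ref{q:main} in full. The case where all obstructions to hyperbolicity are recurrent and not Collet--Eckmann remains open, and so does the question in fixed degree.

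In \S\ref{sec:critical} we show that a non-hyperbolic map without recurrent critical points has a Misiurewicz one. In \S\ref{sec:transversality} we prove that a certain series attached to a Collet--Eckmann orbit is non-zero for some shear. In \S\ref{sec:unfolding} we identify this series with the speed of unfolding and deduce the theorems.

\section{Critical points and hyperbolicity}\label{sec:critical}

\subsection{A linear criterion}
We use the theorem of Sacker--Sell and Selgrade \cite{SS,Se}, see also \cite{M1}: \emph{a continuous invertible linear cocycle over a chain recurrent homeomorphism of a compact metric space is uniformly hyperbolic if and only if it has no non-zero bounded orbit.}

\begin{prop}\label{prop:criterion}
Let $X\subset\jstar$ be a compact invariant set such that $f\vert_X$ is chain recurrent. Then $X$ is a hyperbolic set if and only if it contains no critical point, and in this case it is of saddle type. In particular, $f$ is hyperbolic if and only if it has no critical point.
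\end{prop}

\begin{proof}
The tangent cocycle is hyperbolic exactly when the cotangent cocycle is, so the equivalence is the theorem just quoted. If the unstable space were trivial at some point of $X$, a neighborhood of that point would have bounded forward orbits. This is impossible since $X\subset\fr K^+$. Likewise the stable space is non-trivial. Finally $f\vert_{\jstar}$ is chain recurrent because periodic points are dense, and we conclude with \cite{D1}.
\end{proof}

\subsection{Non-recurrent critical points}

\begin{lem}\label{lem:decay}
Every Misiurewicz critical point is Collet--Eckmann.
\end{lem}

\begin{proof}
Let $(\ell_n)$ be a bounded orbit over $c$. Every unit covector $m$ over $\omega(c)$ has an iterate of norm greater than $2$. By compactness there are an integer $N$ and a neighborhood $U$ of $\omega(c)$ such that $\max_{\abs{i}\leq N}\norm{m_i}\geq 2\norm{m}$ for every covector $m$ over $U$. Choose $n_0$ such that $c_n\in U$ for $n\geq n_0$. The finite numbers $M_j=\sup_{n\geq n_0+jN}\norm{\ell_n}$ satisfy $M_j\leq M_{j-1}/2$ for $j\geq 1$. So $\ell_n$ decays exponentially as $n\to+\infty$. The same argument with $\alpha(c)$ applies as $n\to-\infty$.
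\end{proof}

The next proof uses minimal non-hyperbolic sets, an idea of Liao \cite{Li}.

\begin{prop}\label{prop:misiurewicz}
If $f$ is not hyperbolic and has no recurrent critical point, then it has a Misiurewicz critical point.
\end{prop}

\begin{proof}
Let $\mathcal Z$ be the family of compact invariant subsets of $\jstar$ which contain a critical point. It is non-empty by Proposition \ref{prop:criterion}. The set
\[
\mathcal N=\set{(x,\ell):\ x\in\jstar,\ \norm{\ell}=1,\ \sup_n\norm{\ell_n}\leq 2}
\]
is compact. Every non-zero bounded orbit meets $\mathcal N$ after rescaling. So a compact invariant set belongs to $\mathcal Z$ if and only if $\mathcal N$ has a point above it. It follows that $\mathcal Z$ is closed under intersections of chains, and by Zorn's lemma it has a minimal element $Z$.

Let $c\in Z$ be critical. The compact invariant set $\alpha(c)\cup\omega(c)\subset Z$ does not contain $c$. By minimality it contains no critical point.
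\end{proof}

\subsection{Quasi-hyperbolic maps}
We recall the definition of Bedford and Smillie \cite[\S1]{BS8}. Consider the uniformizations $\psi:\cc\to W^u(p)$ of the unstable manifolds of all saddles, normalized by $\psi(0)=p$ and $\max_{\abs{\zeta}\leq 1}G^+\circ\psi=1$. The map $f$ is \emph{quasi-expanding} if they form a normal family, and \emph{quasi-hyperbolic} if both $f$ and $f^{-1}$ are quasi-expanding.

If $f$ is quasi-expanding, the closure $\Psi$ of this family is a compact set of non-constant entire curves, and $\set{\psi(0):\psi\in\Psi}=\jstar$. Moreover there are $\kappa>1$ and a bijection $\psi\mapsto\tilde\psi$ of $\Psi$ such that
\[
f\circ\psi(\zeta)=\tilde\psi(\lambda_\psi\zeta),\qquad \lambda_\psi\geq\kappa.
\]
The argument below is in the spirit of the stratification by order of vanishing in \cite{BS8,BGS}.

\begin{prop}\label{prop:quasi}
A quasi-hyperbolic map has no recurrent critical point.
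\end{prop}

\begin{proof}
For $\psi\in\Psi$ write $\psi(\zeta)=\psi(0)+a(\psi)\zeta^{k(\psi)}+\cdots$ with $a(\psi)\neq 0$. The order $k$ is upper semicontinuous on $\Psi$, hence bounded. The vectors $a(\psi)$ are bounded by the Cauchy estimates. We have $k(\tilde\psi)=k(\psi)$ and $Df(a(\psi))=\lambda_\psi^{k(\psi)}a(\tilde\psi)$.

Let $c\in\jstar$, and suppose that $c_{n_j}\to c$ with $n_j\to+\infty$. Choose $\psi$ of maximal order among the elements of $\Psi$ with $\psi(0)=c$, and put $a^u=a(\psi)$. Then $Df^{-n}(a^u)\to 0$ as $n\to+\infty$. Let $\psi_n$ be the iterates of $\psi$ in $\Psi$. After extraction, $\psi_{n_j}$ converges to some $\psi'\in\Psi$ with $\psi'(0)=c$. Its order is at least $k(\psi)$, hence equal to $k(\psi)$. Therefore $a(\psi_{n_j})\to a(\psi')\neq 0$, and $\norm{Df^{n_j}(a^u)}\to\infty$.

Since $f^{-1}$ is quasi-expanding, there is also a vector $a^s\neq 0$ at $c$ with $Df^n(a^s)\to 0$ as $n\to+\infty$. The vectors $a^u$ and $a^s$ are thus independent. If $(\ell_n)$ is bounded, the identity $\ell(v)=\ell_n(Df^n(v))$ shows that $\ell$ vanishes on both. So $c$ is not critical. The case $c\in\alpha(c)$ is symmetric.
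\end{proof}

\section{A transversality theorem}\label{sec:transversality}

\subsection{Series of simple fractions}
The following uniqueness theorem goes back to Beurling, Gonchar and Leont'eva; see \cite{RS}, and \cite{Si} for a sharp form. We include a short proof, which is a variant of Gonchar's condenser argument.

\begin{lem}\label{lem:uniqueness}
Let $(z_n)_{n\in\zz}$ be a bounded sequence of distinct complex numbers. Let $(A_n)$ be a summable sequence such that
\begin{equation}\label{eq:tail}
\liminf_{N\to\infty}\Big(\sum_{\abs{n}>N}\abs{A_n}\Big)^{1/N}<1 .
\end{equation}
If $\sum_n A_nz_n^k=0$ for every $k\geq 0$, then all the $A_n$ vanish.
\end{lem}

\begin{proof}
Take $R>\sup\abs{z_n}$ and let $D=\dd_{2R}$. Put
\[
F(z)=\sum_{n}\frac{A_n}{z-z_n},\qquad r_N(z)=\sum_{\abs{n}\leq N}\frac{A_n}{z-z_n}.
\]
The series converges in $L^1(D)$, and $\bar\fr F$ is a non-zero constant times $\sum A_n\delta_{z_n}$. So it is enough to show that $F=0$ almost everywhere in $D$. Expanding in powers of $1/z$, we already know that $F=0$ for $\abs{z}>R$.

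By \eqref{eq:tail} there is $\gamma>0$ such that $\norm{F-r_N}_{L^1(D)}\leq e^{-2\gamma N}$ for infinitely many $N$. We restrict to these values of $N$. By the Borel--Cantelli lemma, for almost every $z\in D$ we have $\abs{F(z)-r_N(z)}\leq e^{-\gamma N}$ when $N$ is large. Consider the Lipschitz functions
\[
u_N=\max\Big(-\gamma,\ \min\Big(0,\ \frac1N\log\abs{r_N}\Big)\Big).
\]
They converge almost everywhere to $-\gamma$ on $\set{F=0}$, and to $0$ on $\set{F\neq 0}$.

The rational function $r_N$ has degree at most $2N+1$. Changing variables, we get
\[
\int_D\abs{\nabla u_N}^2\leq\frac1{N^2}\int_{\set{e^{-\gamma N}<\abs{r_N}<1}}\abs{\frac{r_N'}{r_N}}^2
\leq\frac{2N+1}{N^2}\int_{\set{e^{-\gamma N}<\abs{w}<1}}\frac{dA(w)}{\abs{w}^2}\leq 6\pi\gamma .
\]
Hence the indicator function of $\set{F=0}$ belongs to the Sobolev space $W^{1,2}(D)$. A Sobolev function which takes only two values has zero gradient, so it is constant almost everywhere. Since $F=0$ on $\set{R<\abs{z}<2R}$, it follows that $F=0$ almost everywhere in $D$.
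\end{proof}

\subsection{The unfolding series}
Let $c$ be a Collet--Eckmann critical point, with covector $\ell$. For a polynomial vector field $V$, define
\[
\Sigma(V)=\sum_{n\in\zz}\ell_n\big(V(c_n)\big).
\]
This is the counterpart of the transversality sum of \cite{Le,Av}. The vector field of a shear family is $V(z)=\pi(z)^k e$.

\begin{thm}\label{thm:transversality}
There is a shear family through $f$ whose vector field satisfies $\Sigma(V)\neq 0$.
\end{thm}

\begin{proof}
No non-zero orbit of an invertible matrix tends to $0$ in both directions, so $c$ is not periodic. The points $c_n$ are therefore distinct. Choose $e\neq 0$ outside $\ker\ell$ and outside the countably many lines $\cc\,(c_n-c_m)$, $n\neq m$. Let $\pi$ be a linear form with kernel $\cc e$.

The numbers $z_n=\pi(c_n)$ are bounded and distinct. The coefficients $A_n=\ell_n(e)$ decay exponentially, and $A_0\neq 0$. By Lemma \ref{lem:uniqueness}, $\Sigma(\pi^ke)=\sum A_nz_n^k$ is non-zero for some $k$.
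\end{proof}

The two halves of the series describe the motion of the points whose past or future stays in $B$.

\begin{lem}\label{lem:response}
Let $(f_t)$ be a shear family with vector field $V$. Let $z:\dd_\e\to\cd$ be holomorphic, with $z(0)=c$.
\begin{enumerate}
\item If $f_t^n(z(t))\in B$ for all $t\in\dd_\e$ and $n\leq 0$, then $\ell(z'(0))=\sum_{n\leq 0}\ell_n(V(c_n))$.
\item If $f_t^n(z(t))\in B$ for all $t\in\dd_\e$ and $n\geq 0$, then $\ell(z'(0))=-\sum_{n\geq 1}\ell_n(V(c_n))$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w_n$ be the derivative of $t\mapsto f_t^n(z(t))$ at $0$. Then $w_n=Df(w_{n-1})+V(c_n)$, and so
\[
\ell_n(w_n)-\ell_{n-1}(w_{n-1})=\ell_n(V(c_n)).
\]
By the Cauchy estimates, $w_n$ is bounded for $n\leq 0$ in the first case and for $n\geq 0$ in the second. Thus $\ell_n(w_n)\to 0$ in the corresponding direction, and the sums telescope.
\end{proof}

\section{Unfolding critical points}\label{sec:unfolding}

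\subsection{Bifurcations of periodic points}
Theorem \ref{thm:CE} follows from Theorem \ref{thm:transversality} and the next proposition.

\begin{prop}\label{prop:unstable}
Let $c$ be a Collet--Eckmann critical point. A shear family with $\Sigma(V)\neq 0$ is not stable.
\end{prop}

\begin{proof}
Suppose that the family is stable over $\dd_\e$. We may assume that $K_t$ lies in the interior of $B$ for $t\in\dd_\e$. For $n\geq 1$, the set
\[
P_n=\set{(t,z):\ t\in\dd_\e,\ z\in K_t,\ f_t^n(z)=z}
\]
is then analytic, and proper over $\dd_\e$. Its fibers are compact analytic subsets of $\cd$, hence finite. It is locally defined by two equations in $\cc^3$, so it has pure dimension $1$ and is a branched covering of $\dd_\e$. By stability all its fibers have the same cardinality. It is therefore a disjoint union of holomorphic graphs.

Take saddles $p_j\to c$, with continuations $p_j(t)\in K_t$. By Montel's theorem a subsequence converges to a holomorphic map $z:\dd_\e\to\cd$. We have $z(0)=c$, and the full $f_t$-orbit of $z(t)$ stays in $B$. Both parts of Lemma \ref{lem:response} apply. Subtracting them gives $\Sigma(V)=0$, a contradiction.
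\end{proof}

\begin{cor}\label{cor:pesin}
Let $f$ be stable, and let $\nu$ and $\nu'$ be ergodic measures on $K$, each with one negative and one positive Lyapunov exponent. Let $x$ and $x'$ be Pesin regular points for $\nu$ and $\nu'$ respectively. Then the Pesin manifolds $W^s(x)$ and $W^u(x')$ are transverse at every point of $\jstar$ where they meet.
\end{cor}

\begin{proof}
Suppose that $v\neq 0$ is tangent to both at $c\in\jstar$, and put $\ell=\det(v,\cdot)$. As $n\to+\infty$, the vector $Df^n(v)$ has growth rate $\chi^-(\nu)$, and $Df^{-n}(v)$ has growth rate $-\chi^+(\nu')$. For both measures, $\chi^-+\chi^+=\log\abs{b}$. Since $\norm{\ell_n}=\abs{b}^{-n}\norm{Df^n(v)}$, we get
\[
\frac1n\log\norm{\ell_n}\to-\chi^+(\nu)<0,\qquad \frac1n\log\norm{\ell_{-n}}\to\chi^-(\nu')<0 .
\]
So $c$ is a Collet--Eckmann critical point, which contradicts Theorem \ref{thm:CE}.
\end{proof}

\subsection{Homoclinic tangencies}

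\begin{thm}\label{thm:tangency}
Let $c$ be a Misiurewicz critical point, and let $(f_t)$ be a shear family with $\Sigma(V)\neq 0$. Let $p$ be any saddle periodic point of $f$, with continuation $p_t$. Then there are parameters $t_j\to 0$ such that $W^u(p_{t_j})$ and $W^s(p_{t_j})$ have a tangency in $K_{t_j}$.
\end{thm}

We choose affine coordinates $(x,y)$ centered at $c$ in which $\ell=dy$. The first lemma constructs a stable and an unstable leaf through $c$, and approximates them by leaves of $p$, uniformly in the parameter.

\begin{lem}\label{lem:leaves}
There are $r,\e>0$ and holomorphic functions $s$ and $(s_j)_{j\geq 1}$ on $\dd_r\times\dd_\e$ with the following properties.
\begin{enumerate}
\item $s(0,0)=\fr_xs(0,0)=0$, and the graph of $s(\cdot,0)$ is an open piece of an injectively immersed copy of $\cc$ contained in $K^+$.
\item $s_j\to s$ uniformly, and the graph of $s_j(\cdot,t)$ is contained in $W^s(p_t)$.
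\item The forward $f_t$-orbits of the graphs of $s(\cdot,t)$ and $s_j(\cdot,t)$ stay in $B$.
\end{enumerate}
There are also functions $u$ and $(u_j)$ with the same properties relative to $K^-$, $W^u(p_t)$ and backward orbits.
\end{lem}

\begin{proof}
The restriction of $f$ to $X=\omega(c)$ is chain transitive. By Proposition \ref{prop:criterion}, $X$ is a hyperbolic set of saddle type. So is the maximal invariant set $\Lambda\subset K$ in a small closed neighborhood of $X$.

We apply the shadowing lemma three times. First, the orbit of $c$ converges to $X$, so $c\in W^s(z)$ for some $z\in\Lambda$ whose orbit stays as close to $X$ as we wish. Second, by chain transitivity there is a saddle cycle $Q\subset\Lambda$ as close to $X$ as we wish in the Hausdorff distance. Third, consider the pseudo-orbit which follows the orbit of $z$ up to time $j$ and then jumps to $Q$. It is shadowed by the orbit of a point $z_j\in\Lambda\cap W^s(Q)$. By expansivity, $z_j\to z$.

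For small $t$ the set $\Lambda$ has a hyperbolic continuation. Its local stable manifolds depend holomorphically on $t$ and continuously on the point (see \cite{Jo}). Fix $m$ such that $c_m$ lies in the interior of the local stable manifold of $f^m(z)$. Pull back by $f_t^m$ the continuations of the local stable manifolds of $f^m(z)$ and $f^m(z_j)$.

A vector $v$ tangent to $W^s(z)$ at $c$ satisfies $Df^n(v)\to 0$, so $\ell(v)=\ell_n(Df^n(v))=0$. Hence, near $c$, for small $t$ and large $j$, the pulled back curves are the graphs of functions $s(\cdot,t)$ and $s_j(\cdot,t)$. We have $s(0,0)=\fr_xs(0,0)=0$ and $s_j\to s$. The leaf $W^s(z)\subset K^+$ is an increasing union of disks separated by annuli whose moduli are bounded below. It is therefore biholomorphic to $\cc$, and (1) holds.

So far the graph of $s_j(\cdot,t)$ lies in $W^s(Q_t)$. By \cite[\S9]{BLS}, the unstable manifold of any saddle meets the stable manifold of any other transversally at some point. For each $q\in Q$, choose a transverse intersection of $W^u(q)$ and $W^s(p)$. These finitely many heteroclinic orbits lie in $K$, and they persist for $\abs{t}\leq\e$ if $\e$ is small. By the inclination lemma, which is uniform in $t$, each $s_j$ is a uniform limit of holomorphic functions whose graphs lie in $W^s(p_t)$. Replacing $s_j$ by one of these, at distance less than $1/j$, we get (2).

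All the forward orbits in this construction remain in a small neighborhood of $K$, which gives (3). The unstable case is obtained by considering $\alpha(c)$.
\end{proof}

The second lemma shows that the tangency at $c$ has finite order. It is a form of Ushiki's theorem \cite{Us} for non-periodic leaves.

\begin{lem}\label{lem:finite}
Let $\psi^u,\psi^s:\cc\to\cd$ be injective holomorphic immersions, with images in $K^-$ and $K^+$ respectively. Then they have no germ of curve in common.
\end{lem}

\begin{proof}
Let $\Omega$ be the open set of points near which $\psi^u=\psi^s\circ h$ for some holomorphic germ $h$. These germs define an injective holomorphic function $h$ on $\Omega$. Suppose that $\Omega\neq\emptyset$.

We claim that $h\to\infty$ at every point $\zeta\in\fr\Omega$. Otherwise there are $\zeta_n\in\Omega$ with $\zeta_n\to\zeta$ and $h(\zeta_n)\to w\in\cc$. The smooth germs of curves defined by $\psi^u$ at $\zeta$ and by $\psi^s$ at $w$ then have a non-isolated intersection. So they coincide and $\zeta\in\Omega$, a contradiction.

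Extend $1/h$ by $0$ outside $\Omega$. Away from the possible zero of $h$, this function is continuous, and it is holomorphic wherever it does not vanish. By Radó's theorem it is holomorphic. Its zeros are thus isolated, and $\Omega$ is dense in $\cc$. Hence $\psi^u(\cc)$ is contained in the compact set $K^-\cap K^+$, contrary to Liouville's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tangency}]
Put $\varphi=u-s$ and $\varphi_j=u_j-s_j$. Apply the first part of Lemma \ref{lem:response} to $t\mapsto(0,u(0,t))$, and the second part to $t\mapsto(0,s(0,t))$. This gives
\[
\fr_t\varphi(0,0)=\Sigma(V)\neq 0 .
\]
Near the origin, the zero set of $\varphi$ is therefore a graph $t=T(x)$. Since $\varphi(\cdot,0)$ has a multiple zero at $0$, we have $T(0)=T'(0)=0$. By Lemma \ref{lem:finite}, $\varphi(\cdot,0)$ is not identically zero, so $T$ is not constant.

For large $j$, the zero set of $\varphi_j$ near the origin is a graph $t=T_j(x)$, and $T_j\to T$ uniformly on a fixed disk. By Hurwitz's theorem $T_j'$ has a zero $x_j\to 0$. Put $t_j=T_j(x_j)$, so that $t_j\to 0$. Differentiating the identity $\varphi_j(x,T_j(x))=0$, we obtain
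\[
\varphi_j(x_j,t_j)=\fr_x\varphi_j(x_j,t_j)=0 .
\]
This is a tangency between $W^u(p_{t_j})$ and $W^s(p_{t_j})$. Its orbit stays in $B$ by Lemma \ref{lem:leaves}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We noted in the introduction that the two cases exclude each other. Suppose that $f$ is not hyperbolic. By Proposition \ref{prop:misiurewicz} it has a Misiurewicz critical point, which is Collet--Eckmann by Lemma \ref{lem:decay}. Theorem \ref{thm:transversality} provides a shear family with $\Sigma(V)\neq 0$. This family is not stable by Proposition \ref{prop:unstable}, and it has the required tangencies by Theorem \ref{thm:tangency}. The last assertion is Proposition \ref{prop:quasi}.
\end{proof}

\subsection{Concluding remarks}

\subsubsection{}
In Theorem \ref{thm:CE}, exponential decay can be replaced by the weaker assumption that $(\norm{\ell_n})$ is summable and satisfies \eqref{eq:tail}. The proof is unchanged.

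When $K$ is totally disconnected, summability alone is enough. Indeed, suppose that $\Sigma$ vanishes on all shear fields. Every polynomial is a linear combination of powers of linear forms, so $\Sigma$ vanishes on all polynomial Hamiltonian fields. Let $U\ni c$ be open and closed in $K$. Since $K$ is polynomially convex, the Oka--Weil theorem lets us approximate, uniformly near $K$, the Hamiltonian which is a given linear form near $U$ and zero near $K\setminus U$. Hence $\sum_{c_n\in U}\ell_n=0$. Shrinking $U$ to $c$ gives $\ell=0$, which is absurd.

\subsubsection{}
The results above constrain any counterexample to the first part of Question \ref{q:main}. If $f$ is stable and not hyperbolic, then none of its critical points is Collet--Eckmann. Moreover, by the proof of Proposition \ref{prop:misiurewicz}, each minimal element $Z$ of $\mathcal Z$ is the orbit closure of a recurrent critical point, and every critical point in $Z$ is recurrent. Along such an orbit $\norm{\ell_n}$ may return to its maximal size, and the contributions of nearby points could then cancel for every perturbation. We do not know whether this can happen for a Hénon map.

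\end{document}
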